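\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\hc}{\hat c}
\newcommand{\sslash}{/\!\!/}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Unitarity and the structure of phases of GLSMs}
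\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe an arbitrary phase of a Calabi--Yau gauged linear sigma model $(V,G,\theta,w)$, for any reductive group $G$ acting without strictly semistable points. Each connected component of the critical locus has a single attractor for the R-symmetry. At a general point of this attractor the phase is a hybrid model, whose fiber weights belong to a finite list depending only on the central charge $\hc$. We prove that the full state space, including broad and twisted sectors, is a Hodge diamond of size exactly $\hc$, as unitarity predicts. This holds whenever the canonical bundle of $[V\sslash_\theta G]$ is semiample, and the central charges of all such models form a well-ordered set. When $G$ is a torus, it follows that the $I$-function has its classical shape in every Calabi--Yau phase. The proofs rest on an identity between the central charge and the minimal exponent of $w$.
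\end{abstract}

\maketitle

\section{Introduction}

A \emph{gauged linear sigma model} (GLSM) $(V,G,\theta,w)$ determines an orbifold $Y=[V\sslash_\theta G]$, a function $w\colon Y\to\CC$ with proper critical locus $Z$, and an action of a torus $\CC^*_R$ which scales $w$. Following Witten \cite{Wit}, the pair $(Y,w)$ is called a \emph{phase}. Curve counting invariants of GLSMs were defined by Fan--Jarvis--Ruan \cite{FJR} and Favero--Kim \cite{FK}, among others. Shoemaker \cite{Sho} obtained $I$-functions for them, including for phases which are neither affine, geometric, nor hybrid.

This raises the question of what such a phase looks like. In the three familiar cases $\CC^*_R$ fixes $Z$ pointwise, and $w$ is a family of quasihomogeneous singularities over $Z$. In a typical phase $Z$ has components of several dimensions and is moved by $\CC^*_R$. Aspinwall--Plesser \cite{AP} found that the picture of a family over $Z$ can give wrong predictions already for $Z=\PP^1$. They called such phases \emph{pseudo-hybrid}.

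Mirror symmetry nevertheless makes firm predictions about every Calabi--Yau phase. The state space should have the shape of the cohomology of a compact manifold of dimension $\hc$. It should contain a vacuum of degree zero, and the $I$-function should begin with this vacuum. In physics these are consequences of unitarity \cite{LVW}. In this paper we prove them, and we show that every Calabi--Yau phase is generically hybrid along a canonical subvariety of $Z$.

\subsection{Unitarity}

We scale $\CC^*_R$-weights so that $w$ has weight one, and call them \emph{charges}. At a fixed point $y\in Z$, local coordinates on $Y$ have charges $q_1(y),\dots,q_n(y)\in\QQ$, possibly negative. Set
\[
r:=\min_y\sum_i q_i(y),\qquad \hc:=n-2r .
\]
We call the GLSM \emph{minimal} if $\omega_Y$ is semiample, and \emph{Calabi--Yau} if the character $\det V$ of $G$ has finite order. A Calabi--Yau GLSM is minimal in every phase, and $\hc$ is then the usual central charge.

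The state space $\cH(Y,w)=H^*_{CR}(Y,w^{+\infty})$ has a Hodge bigrading $\bigoplus\cH^{p,q}$, with $p,q\in\QQ$ shifted as usual by the age and by $-r$ (Definition~\ref{d:bigr}). Recall that the \emph{minimal exponent} of a function is the negative of the largest root of its reduced Bernstein--Sato polynomial.

\begin{theorem}[Theorems~\ref{t:exp} and~\ref{t:unit}]\label{t:A}
Let $(V,G,\theta,w)$ be a minimal GLSM. Then the minimal exponent of $w\colon Y\to\CC$ equals $r$, and $\dim Z\le\hc$. Moreover
\[
\cH^{p,q}=0\quad\text{unless}\quad 0\le p,q\le\hc,
\]
while $\cH^{0,0}$ and $\cH^{\hc,\hc}$ are nonzero.
\end{theorem}

For Calabi--Yau affine phases, the Hodge diamond was established by Basalaev--Ionov \cite{BI}. Related properties of stringy $E$-functions of Gorenstein polytopes were conjectured by Batyrev--Nill \cite{BN} and studied by Nill--Schepers \cite{NS}. Theorem~\ref{t:A} allows non-abelian $G$. It requires neither a generic $w$ nor a good lift of $\theta$.

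\subsection{The structure of a phase}

Call a fixed point $y\in Z$ \emph{attracting} if $Z$ has no branch through $y$ in the directions of negative charge (Definition~\ref{d:attr}).

\begin{theorem}[Theorem~\ref{t:center}]\label{t:B}
Let $(V,G,\theta,w)$ be a Calabi--Yau GLSM, and let $W$ be the set of attracting fixed points in a connected component of $Z$.
\begin{enumerate}
\item $W$ is nonempty, closed, irreducible and normal, with rational singularities. It is the locus in that component where the local minimal exponent equals $r$.
\item At a general point of $W$ there are \'etale coordinates $(u,x,z_1,\dots,z_m)$ in which $W=\{u=z=0\}$ and
\[
w=Q(u)+f(x,z).
\]
Here $Q$ is a nondegenerate quadratic form, and $f$ is a quasihomogeneous polynomial in $z$, of order at least three, with weights $q_i\in(0,1)$. We have
\[
\hc=\dim W+\sum_{i=1}^m(1-2q_i),\qquad m\le 3(\hc-\dim W).
\]
\item There is a class $\mathbf 1_W\in\cH^{0,0}$ such that $\theta^j\cup\mathbf 1_W\ne0$ exactly when $j\le\dim W$.
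\end{enumerate}
\end{theorem}

We call $W$ the \emph{center} of the component, and $(\dim W;q_1,\dots,q_m)$ its \emph{type}. The hybrid description over all of $Z$ is replaced by one over $W$, whose fibers may have non-isolated singularities. Cup product with $\theta$ is the logarithm of the unipotent part of the monodromy around the limit point of the phase. Part (3) thus shows that $W$, rather than $Z$, governs the monodromy of the vacuum, in agreement with the examples of \cite{AP}.

Although $\dim V$ and $\dim G$ are not bounded by $\hc$, the type is.

\begin{theorem}[Theorem~\ref{t:finite}]\label{t:C}
For each $\hc$, only finitely many types occur among all Calabi--Yau GLSMs of central charge $\hc$. The central charges of all minimal GLSMs form a well-ordered subset of $\QQ_{\ge0}$.
\end{theorem}

For affine phases the first statement is the finiteness theorem of Kreuzer--Skarke \cite{KrS}. Theorem~\ref{t:C} concerns types only: we do not prove that there are finitely many centers or Hodge diamonds.

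\subsection{$I$-functions}

The $I$-functions of \cite{Sho} are allowed to contain positive powers of the loop parameter $\hbar$, and Birkhoff factorization is then needed to extract invariants. For Calabi--Yau models the small $I$-function has no such terms.

\begin{theorem}[Theorem~\ref{t:I}]\label{t:D}
In every phase of a Calabi--Yau GLSM with $G$ a torus, the small $I$-function has the form $I_0+I_1\hbar^{-1}+\dots+I_{\hc}\,\hbar^{-\hc}$, where $I_0$ is a nonzero series with values in $\cH^{0,0}$.
\end{theorem}

\subsection{Plan of paper}

Section~\ref{s:setup} fixes notation and relates the action of $\CC^*_R$ to the Hodge theory of vanishing cycles. Section~\ref{s:exp} computes the minimal exponent. The lower bound comes from a finite measure on the center of minimal exponent of Schnell--Yang \cite{SY}, and the upper bound from a count of equations at an attracting point. Section~\ref{s:unit} proves unitarity. Section~\ref{s:CY} treats Calabi--Yau phases, using an argument modeled on the Koll\'ar--Shokurov connectedness theorem. Section~\ref{s:I} concerns $I$-functions, and Section~\ref{s:ex} gives examples.

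\section{GLSM setup and the state space}\label{s:setup}

\subsection{Setup}

We use the conventions of \cite[Section~2]{Sho}.

\begin{definition}
A GLSM consists of a vector space $V$ on which $\CC^*_R$ acts with non-negative weights, a reductive group $G\subset GL(V)$ commuting with $\CC^*_R$, a character $\theta$ of $G$, and a nonzero $G$-invariant polynomial $w$ of weight $d>0$. We require that $G\cap\CC^*_R=\langle J\rangle$ has order $d$, that $V^{ss}(\theta)=V^s(\theta)$, and that the critical locus $Z$ of $w$ on $Y=[V^{ss}(\theta)/G]$ is nonempty and proper.
\end{definition}

Let $n=\dim Y$ and $\Gamma=G\cdot\CC^*_R$. Let $\xi\colon\Gamma\to\CC^*$ be the character by which $\Gamma$ scales $w$; its kernel is $G$. The coarse space $|Y|$ is projective over $Y_0=\operatorname{Spec}\CC[V]^G$. We also write $\theta$ for the resulting ample class.

Let $E$ be the vector field generating $\CC^*_R$, scaled so that $E(w)=w$. This relation gives $Z\subset w^{-1}(0)$. A function or form is \emph{homogeneous of charge $q$} if $\Lie_E$ multiplies it by $q$.

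By a \emph{fixed point} we mean a point $y$ of $|Y|$ fixed by $\CC^*_R$. If $v\in V^{ss}$ represents it, then $\xi$ maps the stabilizer $\Gamma_v$ onto $\CC^*$ with finite kernel. Let $\zeta\in\Lie\Gamma_v$ be the element with $d\xi(\zeta)=1$. Choose a $\Gamma_v$-stable complement $\Sigma$ to $\mathfrak g\cdot v$ in $V$. Near $v$, the affine space $v+\Sigma$ is an \'etale chart of $Y$, and $E$ pulls back to the linear vector field of $\zeta$. Its eigenvalues $q_1(y),\dots,q_n(y)\in\QQ$ are the \emph{charges at $y$}. Put $r(y)=\sum q_i(y)$.

In this chart the fixed points are those where all coordinates of nonzero charge vanish. The charges are therefore locally constant on the fixed locus. We write $Z^R$ for the set of fixed points of $Z$.

\begin{lemma}\label{l:split}
At $y\in Z^R$ there are homogeneous \'etale coordinates $(u,z)$ such that $w=Q(u)+f(z)$, with $Q$ a nondegenerate quadratic form and $f\in(z)^3$. The multiset of charges of $u$ is invariant under $q\mapsto1-q$.
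\end{lemma}

\begin{proof}
Split $\Sigma$ equivariantly into the kernel of the Hessian and a complement. The usual proof of the splitting lemma solves $\partial w/\partial u=0$ and then takes the square root of a matrix near the identity. Both steps have unique solutions, so both respect the grading. The last claim holds because $Q$ is nondegenerate of charge one.
\end{proof}

\begin{definition}\label{d:attr}
A point $y\in Z^R$ is \emph{attracting} if, near $y$, it is the only point of $Z$ at which all coordinates of non-negative charge vanish.
\end{definition}

If $y$ is not attracting, some nonconstant orbit in $Z$ tends to $y$ as $\lambda\to\infty$. Attracting points form an open subset of $Z^R$, by semicontinuity of fiber dimension.

\begin{definition}
The GLSM is \emph{minimal} if a positive power of $\omega_Y$ is globally generated. It is \emph{Calabi--Yau} if $\det V$ is a character of $G$ of finite order. We put $r=\min_{y\in Z^R}r(y)$ and $\hc=n-2r$.
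\end{definition}

The bundle $\omega_Y$ corresponds to the character $(\det V)^{-1}\otimes\det\mathfrak g$, and $\det\mathfrak g$ has finite order. In the Calabi--Yau case a power of $\omega_Y$ is thus trivialized by a homogeneous section. Then $r(y)$ is the sum of the charges of the coordinates of $V$, for every fixed point $y$.

\subsection{Minimal exponents}

Write $\alpha_y(f)$ for the minimal exponent of a nonzero germ $f$ vanishing at $y$. Given coordinates, call real weights $\omega_i\ge0$ \emph{admissible} for $f$ if every monomial of its Taylor series has weight at least one.

\begin{lemma}\label{l:bounds}
\begin{enumerate}
\item $\alpha_y(f_1+f_2)\le\alpha_y(f_1)+\alpha_y(f_2)$ whenever the three germs are nonzero.
\item Let $\omega$ be admissible for $f\neq0$. Then $\alpha_y(f)\le\sum\omega_i$ at every critical point $y$ near the origin at which the coordinates of positive weight vanish.
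\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is in \cite[Section~6]{MP}. Part (2), for a polynomial, positive weights and $y=0$, is \cite[Proposition~2.1]{CDM}. Zero weights follow by taking a limit. General germs follow by truncation, since a change of order $e$ alters the minimal exponent by at most $n/e$ \cite[Section~6]{MP}. Finally, translating the variables of weight zero preserves admissibility.
\end{proof}

Apply (2) at a general point $y$ of a component $C$ of the critical locus in $f^{-1}(0)$, with weight $1/2$ on the normal coordinates. On a space of dimension $n$ this gives
\begin{equation}\label{e:dim}
\alpha_y(f)\le\tfrac12(n-\dim C).
\end{equation}

\subsection{Vanishing cycles}\label{ss:van}

In this subsection $X$ is $Y$, a component of the inertia stack on which $w\ne0$, or a cover $[V^{ss}/G']$ with $G'\subset G$ of finite index. We allow some connected components of the critical locus to be deleted from $X$. Here $n$ denotes $\dim X$.

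We recall Saito's microlocal $V$-filtration from \cite[Section~1.3]{Sa4}. Let $B=\cO_X[\partial_t,\partial_t^{-1}]\delta$. The function $t$ and a vector field $\eta$ act by
\begin{equation}\label{e:B}
t(h\partial_t^k\delta)=wh\partial_t^k\delta-kh\partial_t^{k-1}\delta,\qquad
\eta(h\partial_t^k\delta)=\eta(h)\partial_t^k\delta-\eta(w)h\partial_t^{k+1}\delta.
\end{equation}
Let $F_pB$ consist of the terms with $k\le p$. There is a canonical decreasing filtration $\cV^\gamma B$, indexed discretely by $\QQ$, with $\partial_t\cV^\gamma=\cV^{\gamma-1}$. The filtered $D_X$-module $M^\gamma=\gr_\cV^\gamma B$ is supported on the critical locus, and $N=\partial_tt-\gamma$ is nilpotent on it. The induced ideals $\cV^\gamma\cO_X\subset\cO_X=\gr_0^FB$ satisfy
\begin{equation}\label{e:V}
\gr^F_kM^\gamma\cong\gr_\cV^{\gamma+k}\cO_X,\qquad
\alpha_y(w)=\max\{\gamma:\cV^\gamma\cO_{X,y}=\cO_{X,y}\}.
\end{equation}
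Let $L$ be the monodromy filtration of $N$, centered at zero. We place the de Rham complex in degrees $-n,\dots,0$, and filter it by
\[
F_p\DR(M)=[F_{p-n}M\to\dots\to\omega_X\otimes F_pM].
\]
We use the following results of Saito \cite{Sa1,Sa2}.
\begin{enumerate}
\item[(S1)] The sum of the $M^\gamma$ over $0\le\gamma<1$ underlies the mixed Hodge module of vanishing cycles of $\QQ_X[n]$. Its weight filtration is a shift of $L$, centered at $n$ when $\gamma=0$. The isomorphism $N^j\colon\gr^L_jM^\gamma\to\gr^L_{-j}M^\gamma$ carries $F_p$ onto $F_{p+j}$. The Lefschetz decomposition respects $F$, and the primitive parts are canonically polarized Hodge modules.
\item[(S2)] For $M=M^\gamma$ or $M^\gamma/L_jM^\gamma$, the spectral sequence of $F$ on $\HH^*(X,\DR M)$ degenerates at $E_1$.
\item[(S3)] On each $\HH^i(X,\DR M^\gamma)$, the filtration induced by $L$ is the monodromy filtration of $N$. Hard Lefschetz holds for $\theta$.
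\end{enumerate}

Statement (S1) is \'etale local. To obtain (S2) and (S3) on the stack $X$, embed $|X|$ as a closed subvariety of a smooth quasi-projective variety. On a chart $[U/H]$ with $H$ finite, the filtered direct image of $\cO_X$ is the $H$-invariant part of that of $\cO_U$. It therefore underlies the pure Hodge module $\QQ_{|X|}[n]$. Finite direct images commute with vanishing cycles and with the filtered de Rham functor, so we may compute on $|X|$. Now compactify $w\colon|X|\to\CC$ to a projective morphism and take the intersection complex. Since the critical locus is proper, our vanishing cycles are a direct summand of the vanishing cycles of this complex, to which Saito's theorems apply.

Let $\CC^*_R$ act on $B$, giving $\delta$ charge $0$ and $\partial_t$ charge $-1$. The action preserves $F$. It also preserves $\cV$, because this filtration is canonical.

\begin{lemma}\label{l:charge}
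The operator $N$ vanishes on $\HH^*(X,\DR M^\gamma)$. This space and the spaces $\HH^*(X,\gr^F_p\DR M^\gamma)$ have pure charge $\gamma$.
\end{lemma}

\begin{proof}
By \eqref{e:B}, the operator $E+\partial_tt$ sends $h\partial_t^k\delta$ to $(E(h)-kh)\partial_t^k\delta$. It is therefore the generator of the action on $B$. By Cartan's formula the generator on $\DR M^\gamma$ is
\[
(\nabla\iota_E+\iota_E\nabla)+\gamma+N,
\]
which acts on hypercohomology as $\gamma+N$. Computing with a cover of $|X|$ by $\CC^*_R$-stable affine open sets shows that the generator is diagonalizable. Hence $N=0$ and the charge is $\gamma$. The last claim follows from (S2).
\end{proof}

\subsection{The state space}

The state space is
\[
\cH(Y,w)=\bigoplus H^*(Y_g,w^{+\infty}),
\]
where $Y_g$ runs over the components of the inertia stack, and $w^{+\infty}=\{\re w>C\}$ for $C\gg0$. Using the action of $\RR_{>0}\subset\CC^*_R$, we may take $C=0$.

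The critical locus of $w$ on $Y_g$ is the preimage of $Z$, because $dw$ is $g$-invariant. Let $n_g=\dim Y_g$, and let $\alpha_g$ be the least minimal exponent of $w|_{Y_g}$. Put $\alpha_g=0$ if $w|_{Y_g}=0$, and $\alpha_g=\infty$ if there are no critical points.

\begin{proposition}\label{p:sector}
The group $H^k(Y_g,w^{+\infty})$ carries a pure Hodge structure of weight $k$, and $\theta^{n_g-k}$ maps it isomorphically onto $H^{2n_g-k}(Y_g,w^{+\infty})$ for $k\le n_g$. Its Hodge types $(a,b)$ satisfy $\alpha_g\le a,b\le n_g-\alpha_g$.
\end{proposition}

\begin{proof}
If $w|_{Y_g}=0$, then $Y_g$ is proper and this is classical. Otherwise, let $\pi\colon|Y_g|\to Y_0$ be the natural proper map, and put $\mathcal F=R\pi_*R\Gamma_{\re w\le0}\QQ$. This complex is constant along the orbits of $\RR_{>0}$, which contract $Y_0$ onto its fixed locus. By \cite[Proposition~3.7.5]{KS}, its cohomology on $Y_0$ and its cohomology on $w^{-1}(0)$ both restrict isomorphically to that fixed locus. The former is $H^*(Y_g,w^{+\infty})$. By proper base change, the latter is the cohomology of the vanishing cycles. Hence
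\[
H^k(Y_g,w^{+\infty})\cong\bigoplus_{0\le\gamma<1}\HH^{k-n_g}(Y_g,\DR M^\gamma).
\]

Since $J\in G$, all charges on the right are integers. By Lemma~\ref{l:charge} only $\gamma=0$ contributes, and $N=0$. Purity and Hard Lefschetz now follow from (S1) and (S3).

The Hodge piece $\gr_F^a$ is the cohomology of $\gr^F_{n_g-a}\DR M^0$. By \eqref{e:V} this complex is zero if $n_g-a<\alpha_g$. Together with Hodge symmetry, this gives $a,b\le n_g-\alpha_g$. Hard Lefschetz exchanges the types $(a,b)$ and $(n_g-b,n_g-a)$, which gives the lower bounds.
\end{proof}

\begin{definition}\label{d:bigr}
A class of type $(a,b)$ on $Y_g$ has bidegree $(p,q)=(a+\age(g)-r,\ b+\age(g)-r)$. Here $\age(g)=\sum a_i$, where $g$ acts on the tangent space of $Y$ with eigenvalues $e^{2\pi ia_i}$ and $0\le a_i<1$.
\end{definition}

We have $Y_g\cong Y_{g^{-1}}$ and $\age(g)+\age(g^{-1})=n-n_g$. Proposition~\ref{p:sector} therefore gives
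\begin{equation}\label{e:sym}
\dim\cH^{p,q}=\dim\cH^{q,p}=\dim\cH^{\hc-p,\hc-q}.
\end{equation}

\section{The minimal exponent of a phase}\label{s:exp}

In this section the GLSM is minimal. We fix a connected component of $Z$ and delete the others from $Y$. Thus $Z$ is connected, and $r$ and $\hc$ refer to this component. Put
\[
\alpha=\min_{y\in Z}\alpha_y(w),\qquad M=M^\alpha .
\]
Let $W$ be the closed substack defined by $\cV^{>\alpha}\cO_Y$. By \eqref{e:V}, its points are those with $\alpha_y(w)=\alpha$, and
\[
F_{-1}M=0,\qquad F_0M=\cO_W\,\delta .
\]

\subsection{A lower bound}

Let $\ell$ be the largest integer with $F_0\gr^L_\ell M\ne0$. For $j>0$, (S1) gives $F_0\gr^L_{-j}M=N^jF_{-j}\gr^L_jM=0$. Hence $\ell\ge0$ and $F_0L_{-1}M=0$.

\begin{proposition}\label{p:measure}
We have $F_0\gr^L_\ell M=\bigoplus\cO_T$ for finitely many disjoint integral closed substacks $T\subset W$. Every point $y$ of each $T$ is fixed and satisfies $r(y)=\alpha$. In particular $\alpha\ge r$.
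\end{proposition}

\begin{proof}
The first claim is the construction of the center of minimal exponent in \cite{SY}, which we recall. Since $F_{-1}M=0$, the sheaf $F_0\gr_\ell^LM$ lies in the primitive part $P\subset\gr_\ell^LM$. Decompose $P=\bigoplus P_T$ by strict support. If $F_0P_T$ is nonzero, it is the lowest Hodge piece of $P_T$, and so it is a torsion-free $\cO_T$-module \cite{Sa3}. The sum of these modules is generated by the single section $\delta$. Thus the nonzero summands are the sheaves $\cO_T$, and their supports are disjoint.

Fix such a $T$. It is $\CC^*_R$-stable. On a smooth, dense, stable open substack $T^\circ$, the module $P_T$ is a polarized variation of Hodge structure $\mathbb V$, and
\[
\omega_Y|_{T^\circ}\cong\omega_Y\otimes F_0P_T|_{T^\circ}=\omega_{T^\circ}\otimes F^{\mathrm{top}}\mathbb V .
\]
The flat Hermitian form polarizing $\mathbb V$ is definite on $F^{\mathrm{top}}\mathbb V$. A local generator $\tau$ of $\omega_Y$ therefore defines a positive volume form $|\tau|^2$ on $T^\circ$. This form is integrable near every point of $T$. Indeed, sections of the lowest Hodge piece of a polarized Hodge module with strict support are locally square integrable for the Hodge metric \cite{Sa3,SZ}.

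By \eqref{e:B} we have $E\delta=-\partial_tt\delta=-(\alpha+N)\delta$ in $M$. Since $NL_\ell\subset L_{\ell-2}$, this becomes $E\delta=-\alpha\delta$ in $P_T$. The polarization is flat, so
\begin{equation}\label{e:lie}
\Lie_E|\tau|^2=\Big(\frac{\Lie_E\tau}{\tau}-\alpha\Big)|\tau|^2 .
\end{equation}

By minimality, some power $\omega_Y^{e}$ has a homogeneous section $\sigma$ which is not identically zero on $T$. Let its charge be $es$. Writing $\sigma=h\tau^e$ locally, put $\mu=|h|^{2/e}|\tau|^2$. This is a well-defined nonzero measure on $T^\circ$. Its total mass is finite, because $T$ is proper. By \eqref{e:lie}, $\Lie_E\mu=(s-\alpha)\mu$, that is,
\[
\lambda^*\mu=|\lambda|^{2d(s-\alpha)}\mu\qquad(\lambda\in\CC^*_R).
\]
Comparing total masses gives $s=\alpha$. Hence $\mu$ is invariant.

If $\CC^*_R$ acted nontrivially on $|T|$, there would be a homogeneous rational function $\phi$ on $T$ of nonzero charge. The image of $\mu$ under $\log|\phi|$ would be a nonzero finite translation-invariant measure on $\RR$, which is absurd. So every point of $T$ is fixed. At a point $y\in T$ where $\sigma$ does not vanish we have $r(y)=s=\alpha$, and $r(y)$ is constant on $T$.
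\end{proof}

\subsection{An upper bound}

For $q\in\RR$, let $\bar q$ be the point of $[0,1]$ nearest to $q$. If $f$ is homogeneous of charge one in variables of charges $q_i$, then the weights $\bar q_i$ are admissible. Indeed, a monomial either contains a variable with $q_i>1$, or has $\bar q_i\ge q_i$ for all of its variables.

\begin{theorem}\label{t:exp}
We have $\alpha=r$. There is an attracting point $y$ with $r(y)=r$. Every such point lies in $W$, and there the variables $z$ of Lemma~\ref{l:split} have charges in $[0,1]$.
\end{theorem}

\begin{proof}
We first find $y$. Let $\mathcal L$ be $\omega_Y$ or the ample bundle defined by $\theta$. For a fixed point $y$, choose a homogeneous section $\sigma$ of a power $\mathcal L^e$ with $\sigma(y)\ne0$. Let $\chi_{\mathcal L}(y)$ be its charge divided by $e$. This number is independent of the choices and locally constant in $y$, and $\chi_{\omega_Y}(y)=r(y)$.

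Suppose that a nonconstant orbit tends to $y$ as $\lambda\to\infty$ and to $y'$ as $\lambda\to0$. Choose sections $\sigma,\sigma'$ of the same power for $y$ and $y'$. Neither vanishes on the orbit, and $\sigma/\sigma'$ has a limit as $\lambda\to0$. Hence $\chi_{\mathcal L}(y)\ge\chi_{\mathcal L}(y')$. If equality holds, then $\sigma$ has no zero on the closure of the orbit, which is impossible for ample $\mathcal L$. Since $Z$ is proper, every orbit in $Z$ has both limits. So a point which minimizes $\chi_\theta$ among the points of $Z^R$ with $r(y)=r$ is attracting.

Now let $y$ be any attracting point with $r(y)=r$. Write $w=Q(u)+f(z)$, and let $q_i$ be the charge of $z_i$. Put
\[
a=\sum_{q_i<0}|q_i|,\qquad b=\sum_{q_i>1}(q_i-1).
\]
For $s>0$, consider the coordinate subspace spanned by the $z_i$ with $q_i\le-s$. The derivative $\partial f/\partial z_j$ has charge $1-q_j$ and order at least two. So it vanishes identically on this subspace unless $1-q_j\le-2s$. Since $y$ is attracting, the remaining derivatives cut out the origin. Therefore
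\[
\#\{i:q_i\le-s\}\le\#\{j:q_j\ge1+2s\}.
\]
Integrating over $s>0$ gives $a\le b/2$.

Apply Lemma~\ref{l:bounds}(2), with weight $1/2$ on each $u_j$ and weight $\bar q_i$ on $z_i$. The charges of the $u_j$ have average $1/2$, so these weights have sum $r+a-b$. With Proposition~\ref{p:measure} we obtain
\[
r\le\alpha\le\alpha_y(w)\le r+a-b\le r-b/2 .
\]
Hence $a=b=0$ and $\alpha_y(w)=\alpha=r$.
\end{proof}

\subsection{The hybrid normal form}

\begin{lemma}\label{l:open}
Let $f(x,z)\in(z)^3$. Let $\omega$ have the least sum among admissible weights which vanish on $x$. Suppose that $z=0$ at every critical point where the coordinates of positive weight vanish. Then $0<\omega(z_i)<1$ for all $i$.
\end{lemma}

\begin{proof}
Lowering to one any weight that exceeds one preserves admissibility. So all weights are at most one. Let $z'$ be the $z$-variables of weight zero and $z''$ those of weight one. Let $n'$ and $n''$ be their numbers.

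On the subspace with coordinates $(x,z')$, the only derivatives of $f$ which can be nonzero are the $\partial f/\partial z''_j$. By hypothesis they cut out $\{z'=0\}$, so $n'\le n''$.

Now give $z'$ weight $\varepsilon$ and $z''$ weight $1-2\varepsilon$. A monomial of $f$ divisible by $z_j''$ has either a further factor of positive weight or at least two factors from $z'$. Thus the new weights are admissible for small $\varepsilon>0$. Their sum has changed by $\varepsilon(n'-2n'')$. Hence $n'\ge2n''$, and so $n'=n''=0$.
\end{proof}

\begin{proposition}\label{p:hybrid}
Let $A$ be an irreducible component of $Z^R$ containing an attracting point with $r(y)=r$. At a general point of $A$ there are homogeneous \'etale coordinates $(u,x,z_1,\dots,z_m)$ with
\[
A=\{u=z=0\},\qquad w=Q(u)+f(x,z),\qquad f\in(z)^3 .
\]
The $x_i$ have charge zero and the $z_i$ have charges $q_i\in(0,1)$. These charges have the least sum among admissible weights for $f$ which vanish on $x$. Moreover
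\[
\hc=\dim A+\sum_{i=1}^m(1-2q_i),\qquad m\le3(\hc-\dim A).
\]
\end{proposition}

\begin{proof}
A general point $y\in A$ is attracting and has $r(y)=r$. Near $y$ the reduced locus $Z^R$ is smooth and equal to $A$, and the Hessian of $w$ has constant rank along it. Apply Lemma~\ref{l:split}. Change the variables of charge zero so that some of them, called $x$, are coordinates on $A$, and the others vanish on $A$. Call all the remaining variables of $f$ again $z$. The Hessian of $f$ vanishes along $A$, so $f\in(z)^3$. By Theorem~\ref{t:exp}, the charges $q_i$ of $z$ lie in $[0,1]$.

Let $\nu$ be the rank of $Q$. If $\omega$ is admissible for $f$ and vanishes on $x$, then
\[
\frac\nu2+\sum q_i=r=\alpha_y(w)\le\frac\nu2+\sum\omega(z_i).
\]
So the charges have the least sum. A critical point at which the coordinates of positive charge vanish is fixed, and hence has $z=0$. Lemma~\ref{l:open} now gives $0<q_i<1$.

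The formula for $\hc$ follows from $n=\nu+\dim A+m$. The weights $\omega(z_i)=1/3$ are admissible, so $\sum q_i\le m/3$. This gives $\hc-\dim A\ge m/3$.
\end{proof}

Since the $q_i$ are positive, $f$ is a polynomial in $z$.

\section{Unitarity}\label{s:unit}

We return to the whole critical locus. By Theorem~\ref{t:exp}, applied to each connected component, the minimal exponent of $w$ on $Y$ is $r$.

\begin{lemma}\label{l:age}
For a minimal GLSM, $\alpha_g+\age(g)\ge r$ for every component $Y_g$.
\end{lemma}

\begin{proof}
At a critical point $y$ of $Y_g$, choose coordinates $(x,z)$ on $Y$ such that $g$ fixes $x$ and multiplies $z_i$ by $e^{2\pi ia_i}$, with $0<a_i<1$. Write $w=w(x,0)+h(x,z)$. Every monomial of $h$ is $g$-invariant and involves $z$. Its weight with respect to the $a_i$ is therefore a positive integer. In particular $h\in(z)^2$. If $h\ne0$, Lemma~\ref{l:bounds}(2) gives $\alpha_y(h)\le\age(g)$. Then Lemma~\ref{l:bounds}(1) gives
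\[
r\le\alpha_y(w)\le\alpha_y(w|_{Y_g})+\age(g).
\]
The same inequality holds if one of the two summands of $w$ is zero, with the convention $\alpha_y(0)=0$.
\end{proof}

\begin{theorem}\label{t:unit}
For a minimal GLSM, $\dim Z\le\hc$, and $\cH^{p,q}=0$ unless $0\le p,q\le\hc$. Let $A$ be an irreducible component of $Z^R$ containing an attracting point with $r(y)=r$. Then there is a class $\mathbf 1_A\in\cH^{0,0}$ such that $\theta^j\cup\mathbf 1_A\ne0$ exactly when $j\le\dim A$. In particular $\cH^{0,0}$ and $\cH^{\hc,\hc}$ are nonzero.
\end{theorem}

\begin{proof}
The bound on $\dim Z$ is \eqref{e:dim}. Proposition~\ref{p:sector} and Lemma~\ref{l:age} give $p,q\ge0$, and \eqref{e:sym} then gives $p,q\le\hc$.

Take a general point $y=[v]$ of $A$, with the coordinates of Proposition~\ref{p:hybrid}. Put $g=\exp(2\pi i\zeta)\in\Gamma_v$. Since $\xi(g)=1$, we have $g\in G$. It multiplies a coordinate of charge $q$ by $e^{2\pi iq}$. So the coordinates on $Y_g$ near $y$ are $x$ and the $u_j$ of integral charge. The form $Q$ pairs those of positive charge with those of non-positive charge, and we may assume
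\[
w|_{Y_g}=u_1^+u_1^-+\dots+u_c^+u_c^-,\qquad n_g=\dim A+2c .
\]
The sum $\lfloor q\rfloor+\lfloor1-q\rfloor$ is $1$ for integral $q$ and $0$ otherwise. Hence
\[
r-\age(g)=\sum_{i=1}^n\lfloor q_i(y)\rfloor=c .
\]

In a $\CC^*_R$-stable affine neighborhood of $y$ in $|Y_g|$, take the common zero locus of the homogeneous functions of positive charge. Near $y$ it is $\{u^+=0\}$. Let $D\subset Y_g$ be the closure of its component through $y$. As $w$ vanishes on $D$, the cycle class of $D$ defines
\[
\mathbf 1_A:=[D]\in H^{2c}(Y_g,w^{+\infty}).
\]
In a small ball around $y$, the cycle $D$ meets the disc $\{x=0,\ u^-=\overline{u^+}\}$ transversally in one point, and $\re w>0$ on the boundary of this disc. Hence $\mathbf 1_A\neq0$.

By Lemma~\ref{l:age} we have $\alpha_g\ge c$. So Proposition~\ref{p:sector} shows that $\mathbf 1_A$ has type $(c,c)$, that is, bidegree $(0,0)$. By Hard Lefschetz, $\theta^{\dim A}\cup\mathbf 1_A\ne0$. Higher powers of $\theta$ kill $\mathbf 1_A$, because this sector has no cohomology in degrees above $2n_g-2c$. Finally, such an $A$ exists by Theorem~\ref{t:exp}, and $\cH^{\hc,\hc}\ne0$ by \eqref{e:sym}.
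\end{proof}

\begin{corollary}
Suppose that a minimal GLSM has $\hc<1$. Then $Z$ is finite, every critical point is of type $ADE$, and $\hc=1-2/h$ for an integer $h\ge2$.
\end{corollary}

\begin{proof}
We have $\dim Z=0$. Apply Proposition~\ref{p:hybrid} to each point of $Z$. Up to a quadratic form, we obtain an isolated quasihomogeneous singularity with $\sum(1-2q_i)<1$. Such a singularity is simple \cite{KSa}, and the sum equals $1-2/h$, with $h$ the Coxeter number.
\end{proof}

\section{Calabi--Yau phases}\label{s:CY}

\subsection{The center}

\begin{theorem}\label{t:center}
Let the GLSM be Calabi--Yau. Fix a connected component of $Z$, and let $W$ be as in Section~\ref{s:exp}. Then $W$ is integral and normal, with rational singularities. It is a connected component of $Z^R$, and its points are exactly the attracting points in the given component of $Z$. Proposition~\ref{p:hybrid} and Theorem~\ref{t:unit} apply with $A=W$.
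\end{theorem}

\begin{proof}
Let $G'\subset G$ be the kernel of $(\det V)^{-1}\otimes\det\mathfrak g$. Then $[V^{ss}/G']\to Y$ is finite \'etale. A connected component of the preimage of $Z$ surjects onto a connected component of $Z$, and minimal exponents and charges are unchanged. Neither Section~\ref{ss:van} nor Section~\ref{s:exp} needs the condition $J\in G$. So, to prove the assertions about $W$, we may assume that $Z$ is connected and that $\omega_Y$ is trivialized by a form $\Omega$.

\emph{Step 1: $W$ is reduced and pointwise fixed.} We claim that $\ell=0$. The section $\Omega\otimes\delta$ of $\omega_Y\otimes F_0M=F_0\DR M$ defines a class in $\HH^0(Y,\DR M)$. By Lemma~\ref{l:charge}, $N=0$ on this space. So by (S3) the class comes from $\HH^0(Y,\DR L_0M)$.

If $\ell>0$, the class therefore vanishes in $\HH^0(Y,\DR(M/L_{\ell-1}M))$. But there it is the class of a nonzero section of $\omega_Y\otimes F_0(M/L_{\ell-1}M)$. This contradicts (S2), and the claim follows.

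Hence $\cO_W=F_0M=F_0\gr^L_0M$. By Proposition~\ref{p:measure}, $W$ is a disjoint union of integral substacks, each fixed pointwise. It is also the center of minimal exponent in the sense of \cite{SY}, which is shown there to be normal with rational singularities.

\emph{Step 2: $W$ is connected.} The complex $K=\gr_0^F\DR B$ is the Koszul complex $(\Omega_Y^\bullet,-dw\wedge)$, ending with $\omega_Y$ in degree zero. It is filtered by the equivariant subcomplexes $K^\gamma=\gr_0^F\DR\cV^\gamma B$. By \eqref{e:V},
\[
K^\alpha=K,\qquad K/K^{>\alpha}=\omega_Y|_W,\qquad K^\gamma/K^{>\gamma}=\gr^F_0\DR M^\gamma .
\]
Fix $\beta>n/2$. By Lemma~\ref{l:charge}, $H^0(\omega_Y|_W)$ has charge $\alpha$, while all charges in $\HH^1(K^{>\alpha}/K^\beta)$ exceed $\alpha$. So the connecting map between them vanishes, and
\[
\HH^0(K/K^\beta)\longrightarrow H^0(\omega_Y|_W)
\]
is surjective.

By \eqref{e:dim} and \eqref{e:V}, the ideal $\cV^\beta\cO_Y$ vanishes on $Z_{\mathrm{red}}$, and so does $dw$. Since $W$ is reduced, the surjection factors through $H^0(\omega_Y|_{Z_{\mathrm{red}}})$. This space is $\CC\cdot\Omega$, as $Z$ is proper and connected. Thus $H^0(\cO_W)=\CC$.

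\emph{Step 3: $W$ is the set of attracting points.} Here $r(y)=r$ at every fixed point. By Theorem~\ref{t:exp}, attracting points exist and lie in $W$. At such a point the charges outside $[0,1]$ belong to $Q$, so they come in pairs $q,1-q$. Hence
\begin{equation}\label{e:clamp}
\sum_{i=1}^n\overline{q_i(y)}=r .
\end{equation}
By Steps 1 and 2, $W$ lies in a single connected component $C$ of $Z^R$. The charges are constant on $C$, so \eqref{e:clamp} holds at every $y\in C$.

Apply Lemma~\ref{l:bounds}(2) at $y\in C$, with the weights $\overline{q_i(y)}$. It shows that any critical point near $y$ at which the coordinates of positive charge vanish lies in $W$. In particular $y\in W$, so $C=W$. Since $W$ is fixed, the coordinates of negative charge also vanish at such a critical point. Thus $y$ is attracting.
\end{proof}

This proves Theorem~\ref{t:B}. The first part of the proof of Theorem~\ref{t:exp} also shows that every point of $Z$ is joined to a center by a descending chain of orbits.

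The next corollary identifies the phases with maximally unipotent monodromy.

\begin{corollary}\label{c:mum}
Let the GLSM be Calabi--Yau with $\hc\in\ZZ$. Then $\theta^{\hc}$ acts nontrivially on $\cH(Y,w)$ if and only if $w$ is Morse--Bott along some center $W$ at its general point.
\end{corollary}

\begin{proof}
By Proposition~\ref{p:hybrid}, the second condition means that $m=0$, or equivalently that $\dim W=\hc$. In that case $\theta^{\hc}\cup\mathbf 1_W\ne0$. Conversely, $\theta$ acts through $H^*(Z)$, so if $\theta^{\hc}$ acts nontrivially, some component of $Z$ has dimension $\hc$. By \eqref{e:dim} the minimal exponent along this component is $r$. It is therefore a center.
\end{proof}

\subsection{Finiteness}

We use Maclagan's theorem \cite{Mac} in the following form: every infinite sequence of monomial ideals $\mathfrak a_1,\mathfrak a_2,\dots$ in $\CC[z_1,\dots,z_m]$ has terms $\mathfrak a_i\supset\mathfrak a_j$ with $i<j$. This is a standard tool for log canonical thresholds of monomial ideals.

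\begin{theorem}\label{t:finite}
The central charges of minimal GLSMs form a well-ordered subset of $\QQ_{\ge0}$. For each $\hc$, the centers of Calabi--Yau GLSMs of central charge $\hc$ have finitely many types.
\end{theorem}

\begin{proof}
Given a normal form $f(x,z)$ as in Proposition~\ref{p:hybrid}, let $\mathfrak a\subset\CC[z]$ be generated by the monomials in $z$ which occur in $f$. The vector $q=(q_i)$ has the least sum among the vectors $\omega\ge0$ which give weight at least one to every monomial of $\mathfrak a$.

We claim that in the Calabi--Yau case $q$ is the only such minimizer. Suppose that $\omega\ne q$ is another. The monomials of $f$ have $q$-weight exactly one. So for all $s\ge0$ the vector $q+s(\omega-q)$ gives them weight at least one, and it has the same sum as $q$. Take the largest $s$ for which this vector is non-negative. We obtain a minimizer $\omega'$ with a zero entry.

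By Lemma~\ref{l:bounds}(2), a critical point at which the coordinates of positive $\omega'$-weight vanish has minimal exponent at most $r$. By Theorem~\ref{t:center} it lies in $W$, so it has $z=0$. Lemma~\ref{l:open} then says that $\omega'$ has no zero entry. This contradiction proves the claim.

Now take any infinite sequence of minimal GLSMs with bounded central charge, each with a normal form computing its central charge. Since $\dim A+m/3\le\hc$, we may pass to a subsequence on which $\dim A$ and $m$ are constant. Choose $i<j$ with $\mathfrak a_i\supset\mathfrak a_j$. Then $q^{(i)}$ is admissible for $f_j$. So the sum of $q^{(j)}$ is at most that of $q^{(i)}$, which means that $\hc_j\ge\hc_i$. Thus no sequence of central charges is strictly decreasing.

If the models are Calabi--Yau and $\hc_i=\hc_j$, the claim gives $q^{(i)}=q^{(j)}$. So no infinite sequence with fixed $\hc$ has pairwise distinct types.
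\end{proof}

\section{Generating functions}\label{s:I}

Let the GLSM be Calabi--Yau with $G$ a torus. Let $x_i$ be the coordinates of $V$, with characters $\rho_i$ and charges $c_i$. Then $\sum\rho_i=0$ and $\sum c_i=r$. Since $J\in G\subset SL(V)$, both $r$ and $\hc$ are integers.

For $\beta\in\operatorname{Hom}(\widehat G,\QQ)$, put
\[
e_i=\langle\beta,\rho_i\rangle-c_i,\qquad g_\beta=(\exp(-2\pi\sqrt{-1}\,e_i))_i\in G .
\]
Let $D_\beta\subset Y_{g_\beta}$ be the locus, possibly empty, where $x_i=0$ for all $i$ with $e_i\notin\ZZ_{\ge0}$. The potential has degree one for the grading $\deg x_i=-e_i$, so it vanishes on $D_\beta$. We obtain a class $[D_\beta]\in\cH(Y,w)$. The \emph{small $I$-function} is the formal series
\[
I=\sum_\beta\mathsf q^\beta\,[D_\beta]\cup\prod_i\frac{\prod_{b<0}(\rho_i+b\hbar)}{\prod_{b\le e_i,\ b\ne0}(\rho_i+b\hbar)},
\]
where $b$ runs over $e_i+\ZZ$ in the $i$th factor.

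Suppose that $d=1$ and $\CC[V]^\Gamma=\CC$. Then the image of $I$ in $H^*_{CR}(Y)$ is the series, at $\mathbf t=0$, which is lifted to a GLSM $I$-function in \cite[Section~6.3]{Sho}. Series of this form for general charges appear in the work of Aleshkin--Liu \cite{AL}.

\begin{theorem}\label{t:I}
We have $I=I_0+I_1\hbar^{-1}+\dots+I_{\hc}\,\hbar^{-\hc}$, where $I_j$ takes values in $\bigoplus_{p+q=2j}\cH^{p,q}$. For each center $W$, some coefficient of $I_0$ is a nonzero multiple of $\mathbf 1_W$.
\end{theorem}

\begin{proof}
Give $\hbar$ degree one, and give $\cH^{p,q}$ degree $(p+q)/2$. The $i$th factor, together with the contribution of $x_i$ to the codimension of $D_\beta$ in $Y_{g_\beta}$, has degree $-\lceil e_i\rceil$. The age of $g_\beta$ is $\sum(\lceil e_i\rceil-e_i)$. So the coefficient of $\mathsf q^\beta$ has total degree $-\sum e_i-r=0$. The coefficient of $\hbar^{-j}$ therefore has $p+q=2j$. By Theorem~\ref{t:unit} it vanishes unless $0\le j\le\hc$.

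At a general point of $W$, the element $\zeta$ differs from the generator of $\CC^*_R$ by a rational cocharacter of $G$. So it acts on $x_i$ with eigenvalue $-e_i$, for some $\beta$. The element $g$ and the cycle $D$ in the proof of Theorem~\ref{t:unit} are then $g_\beta$ and $D_\beta$. Hence the coefficient of $\mathsf q^\beta\hbar^0$ is a nonzero rational multiple of $\mathbf 1_W$.
\end{proof}

\begin{remark}
If $\dim\cH^{0,0}=1$, then $I_0=F(\mathsf q)\mathbf 1_W$ with $F\ne0$, as for the quintic. Restoring the prefactor $\mathsf q^{\theta/\hbar}$, the term containing $\mathbf 1_W$ has degree exactly $\dim W$ in $\log\mathsf q$.
\end{remark}

\section{Examples and comparisons}\label{s:ex}

\subsection{Affine and geometric phases}

If $G$ is finite, then $W=Z$ is the origin. Theorem~\ref{t:exp} is then the classical fact that the minimal exponent of an isolated quasihomogeneous singularity is the sum of its weights. In the geometric phase of a smooth Calabi--Yau complete intersection, $W=Z$ is the complete intersection and $m=0$.

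\subsection{Hybrid and pseudo-hybrid models}

Let $X=\{f_1=\dots=f_s=0\}\subset\PP^{k-1}$ be a smooth complete intersection of degrees $d_j\ge2$, with index $\iota=k-\sum d_j\ge0$. Let $G=\CC^*$ act with weights $(1,\dots,1,-d_1,\dots,-d_s)$. Put $w=\sum p_jf_j(x)$, and take the phase where $p\ne0$. This phase is minimal, and $Z_{\mathrm{red}}=\PP(d_1,\dots,d_s)$.

There is one component of $Z^R$ for each value $e$ taken by the $d_j$. On it, $x_i$ has charge $1/e$ and $p_j$ has charge $1-d_j/e$. Only the component with $e=d_{\max}$ is attracting, and
\[
\hc=\dim X-2\iota/d_{\max}.
\]
For $\iota>0$ this agrees with the formula of Kuznetsov--Perry \cite{KP} for the upper Serre dimension of the residual category of $X$. For Calabi--Yau threefolds we obtain the following.
\[
\begin{array}{c|c|c|c}
(d_1,\dots,d_s)&\dim Z&\dim W&(q_1,\dots,q_m)\\ \hline
(5)&0&0&(1/5)^5\\
(2,4)&1&0&(1/4)^6,\ 1/2\\
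(2,2,3)&2&0&(1/3)^9\\
(3,3)&1&1&(1/3)^6\\
(2,2,2,2)&3&3&m=0
\end{array}
\]
The models $(2,4)$ and $(3,3)$ both have a rational curve as critical locus, but their centers differ. The first is a pseudo-hybrid in the terminology of \cite{AP}, and the second is a true hybrid. The last row illustrates Corollary~\ref{c:mum}: the potential is a family of quadratic forms over $\PP^3$, nondegenerate only at the general point.

\subsection{A phase which is not minimal}

Let $G=\CC^*\times\mu_2$ act on $\CC^3$ by $(tx_1,tx_2,\pm x_3)$. Put $w=x_3^2$, and let $\CC^*_R$ act with weights $(0,2,1)$. Then $Y=\PP^1\times[\CC/\mu_2]$. The minimal exponent is $1/2$ along all of $Z$, which is moved by $\CC^*_R$. The two fixed points have $r(y)=1/2\pm1$. So Theorem~\ref{t:exp} fails without a positivity assumption on $\omega_Y$.

\end{document}
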